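\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[boxed,section]{algorithm}
\usepackage{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ot}{\widetilde O}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Nearly Optimal Recovery of Wavelet-Sparse Images\\ from Fourier Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how to find the best $k$-term wavelet approximation of an $N$-pixel image from samples of its Fourier transform. This is the basic model of compressed sensing MRI. We give:
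\begin{itemize}
\item A randomized $(k/\eps)\log^{O(1)}N$-time algorithm with a $(1+\eps)$-approximate $\ell_2/\ell_2$ guarantee, for every compactly supported orthonormal wavelet and every constant dimension, and
\item A randomized $s\log^{O(1)}N$-time algorithm for planar images whose gradient is approximately $s$-sparse.
\end{itemize}
Both algorithms sample non-adaptively, and both bounds allow an additive error of $N^{-O(1)}$ times the norm of the image. To our knowledge, the first is the only sublinear-time algorithm for these wavelets that handles worst-case, approximately sparse images.

We also show that $\Omega(k/\eps)$ samples are necessary, even with \emph{adaptive} sampling. The running time is therefore optimal up to polylogarithmic factors.
\end{abstract}

\section{Introduction}

Magnetic resonance imaging (MRI) measures an image through its Fourier coefficients, and the duration of a scan grows with the number of coefficients measured. Compressed sensing shortens the scan by exploiting sparsity~\cite{LDP}. The images in question are seldom sparse pixel by pixel. They are approximately sparse in a \emph{wavelet} basis.

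Let $x$ be an image with $N$ pixels, let $W$ be an orthonormal wavelet transform, and let $c=Wx$. Write $\Err(c,k)$ for the $\ell_2$ distance from $c$ to the nearest $k$-sparse vector. Given query access to the Fourier transform $\wh x$, we seek an $O(k)$-sparse vector $z$ with the \emph{$\ell_2/\ell_2$ guarantee}
\begin{equation}\label{e:goal}
\|c-z\|_2^2\le(1+\eps)\Err^2(c,k)+\delta^2\|c\|_2^2 .
\end{equation}
Here $\delta$ is a precision parameter, on which the cost should depend polylogarithmically. The left side equals the squared error of the reconstructed image $W^*z$. Reading all of $\wh x$ solves the problem in $O(N\log N)$ time, and the question is whether time close to $k$ is enough.

When $W$ is the identity, this is the sparse Fourier transform with the two domains exchanged. That problem is well understood. Following~\cite{GGIMS}, Hassanieh, Indyk, Katabi and Price~\cite{HIKP} solved it in $O(k\log N\log(N/k))$ time for constant $\eps$, and later work treats higher dimensions~\cite{IK,Kap,CL}. These algorithms also apply to band-limited wavelets, whose subbands can be separated in frequency (compare~\cite{CR}). The subbands of the Haar, Daubechies and other compactly supported wavelets overlap in frequency, and this approach breaks down.

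Two lines of work address such wavelets. The first draws frequencies from a non-uniform density and solves a convex program. Krahmer and Ward~\cite{KW} showed that $k\log^{O(1)}N$ samples suffice for the planar Haar basis and for sparse gradients, with $\ell_2/\ell_1$ error bounds that hold for all images at once. Adcock et al.~\cite{AHPR,ABK} developed a multilevel theory for more general wavelets. The second line aims at fast decoding. Chen, Cheng and Sun~\cite{CCS} gave a Prony-type method for exactly sparse wavelet expansions. Chandrasekher, Ocal and Ramchandran~\cite{COR} obtained $O(k\log k)$ time for a one-stage Haar transform, with exactly sparse coefficients in a random model.

This leaves two gaps:
\begin{enumerate}
\item The methods with guarantees for worst-case, approximately sparse images optimize over $N$ variables, and take time at least linear in $N$.
\item The fast methods have guarantees only for exactly sparse inputs.
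\end{enumerate}

\paragraph{Results.}
We close both gaps. Fix the dimension $d$ and any orthonormal filter bank with filters of finite length. We show:
\begin{itemize}
\item Guarantee~\eqref{e:goal} can be achieved, with a $2k$-sparse output, in $(k/\eps)\log^{O(1)}(N/(\eps\delta))$ time (Theorem~\ref{t:main}).
\item The total-variation error bound of~\cite{KW} can be achieved in $s\log^{O(1)}(N/\delta)$ time, where $s$ is the sparsity of the gradient (Corollary~\ref{c:tv}).
\end{itemize}
We assume nothing about the image, and no smoothness or Fourier decay of the wavelet. The first result extends to every wavelet packet basis with $J$ subbands, at the cost of a factor $J^3$. The sample positions are chosen before any value is read.

Theorem~\ref{t:lower} shows that $\Omega(k/\eps)$ samples are needed even by adaptive algorithms. We do not optimize the power of the logarithm, which is large and grows with $d$. Our success probability is for each fixed image, as is usual for $\ell_2/\ell_2$ guarantees.

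\paragraph{Techniques -- overview.}
Our starting point is the scheme of~\cite{HIKP}. It hashes coefficients into bins with a flat window, locates an isolated coefficient from phase differences, and repeats on the residual. Its key observation is that a recovered coefficient is cheap to remove, because it falls into a single bin. This avoids evaluating a sparse sum of exponentials at unstructured points, for which no nearly linear algorithm is known (see~\cite{BKM}).

We would like to run this scheme on each wavelet subband. The obstacle is aliasing. One Fourier coefficient of a subband with $M$ entries is a weighted sum of $N/M$ values of $\wh x$. The weights may decay slowly, so truncating the sum leaves an error proportional to the whole image.

\paragraph{New techniques -- sampling the aliases.}
We cut the frequency domain into $N/M$ boxes, which we call cells, each containing one alias of every frequency of the subband. We then keep a \emph{single} random cell, suitably reweighted. This is a form of variable-density sampling~\cite{KW} in which all samples of one hashing share the same cell. The result is an unbiased estimate of the subband. Its variance is proportional to the energy of the current residual, and so it shrinks as recovery proceeds. Section~\ref{s:env} constructs a suitable distribution on cells for every filter bank.

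\paragraph{New techniques -- updating the residual.}
Every wavelet, at every scale, contributes to every cell, so all recovered coefficients must be subtracted from all samples. The samples form an arithmetic grid that has been wrapped into a cell, and fine-scale wavelets are not periodic under this wrapping. We show that the single-bin property survives. Each recovered coefficient falls into one bin, up to a correction that a short Taylor expansion absorbs. This is the reason for sharing one cell among all samples of a hashing.

\paragraph{New techniques -- combining cells.}
The variance calls for about $1/\eps$ cells, and the accuracy calls for about $k/\eps$ bins. Doing both in the obvious way costs $k/\eps^2$. We instead hash many cells into few bins and few cells into many bins, and combine the outputs in a telescoping sum, as in multilevel Monte Carlo~\cite{Hei,Gil}.

\paragraph{Organization of the paper.}
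Section~\ref{s:prelim} fixes notation. Section~\ref{s:cell} treats a single cell, and Section~\ref{s:general} gives the full algorithm. Section~\ref{s:tv} handles sparse gradients. Section~\ref{s:lower} proves the lower bound. Section~\ref{s:env} constructs the sampling distributions, and Section~\ref{s:open} lists open questions.

\section{Preliminaries}\label{s:prelim}

\paragraph{Notation.}
Let $n=2^m$, $N=n^d$ and $e(\theta)=\exp(2\pi\mathbf i\theta)$. An image is a function $x:\Z_n^d\to\C$. We use the unitary and the unnormalized Fourier transforms
\[
\wh x(\omega)=N^{-1/2}\sum_t x(t)e(-t\cdot\omega/n),\qquad \wt x=\sqrt N\,\wh x .
\]
For $v\in\Z_n$, $|v|$ is the circular distance to $0$, and $\|\cdot\|_\infty$ on $\Z_n^d$ is defined accordingly. The $q$th unit vector is $\mathbf 1_q$. For a vector $c$ and an index set $S$, $c_S$ is the restriction of $c$ to $S$.

Medians of complex numbers are taken separately in the real and imaginary parts. We use the following consequence of the Chernoff bound. If each of $K$ independent estimates is within $\Delta$ of a target with probability at least $8/9$, then their median is within $\sqrt2\Delta$ with probability $1-e^{-\Omega(K)}$.

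\paragraph{Definitions.}
An \emph{orthonormal filter bank} of length $L$ is a pair of polynomials $H_0,H_1$ in $e(-\theta)$, of degree less than $L$, such that the matrix $(H_b(\theta+a/2))_{a,b\in\{0,1\}}$ is unitary for all real $\theta$. In particular,
\begin{equation}\label{e:qmf}
|H_b(\theta)|^2+|H_b(\theta+1/2)|^2=1 .
\end{equation}
The Haar filter bank is $(1\pm e(-\theta))/2$. For a binary word $w$ of length $j\le m$, let
\[
P_w(\theta)=\prod_{i=1}^{j}H_{w_i}(2^{i-1}\theta).
\]

\begin{definition}
A \emph{subband} is a tuple of words $(w^1,\dots,w^d)$, of lengths $j_1,\dots,j_d$. Its parameters are
\[
M_q=n/2^{j_q},\qquad M=\prod_qM_q,\qquad \cT=\prod_q2^{j_q}\Z_n,\qquad P(\omega)=\prod_qP_{w^q}(\omega_q/n).
\]
Its $M$ vectors $\psi_t$, for $t\in\cT$, are given by $\wh{\psi_t}(\omega)=M^{-1/2}P(\omega)e(-t\cdot\omega/n)$.
\end{definition}

Note that $|P|\le1$. The subband of $d$ empty words is the pixel basis. One may repeatedly replace a subband by the two subbands obtained by appending $0$ and $1$ to one of its words. The result is always an orthonormal basis, called a periodic \emph{wavelet packet basis}~\cite[Chapters 7--8]{Mal}. We write $J$ for its number of subbands and $W$ for the unitary map from images to coefficients.

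The standard \emph{wavelet basis} repeatedly splits the all-zero subband along all $d$ axes, and has $J=O(\log n)$. The tensor product of $d$ one-dimensional wavelet bases has $J=O(\log^dn)$.

\begin{definition}\label{d:env}
The \emph{cells} of a subband are the boxes $Q_\ell=\prod_q\{\ell_qM_q,\dots,(\ell_q+1)M_q-1\}$, for $0\le\ell_q<2^{j_q}$. A \emph{$\Lambda$-envelope} is a probability distribution $p$ on cells such that
\[
\max\{|P(\omega)|^2,\ 1/N\}\le\Lambda\,p(\ell)\qquad\text{for all }\ell\text{ and all }\omega\in Q_\ell .
\]
\end{definition}

Lemma~\ref{l:env} gives every subband an envelope with $\Lambda=(4(35L+m+1))^d$. It can be sampled and evaluated in time polynomial in $L$ and $m$. We fix these envelopes from now on.

A \emph{grid} of radius $b'\ge1$ is a list of points $\sigma i+a\in\Z_n^d$, indexed by $i\in\{-b',\dots,b'\}^d$, where $\sigma$ is a $d\times d$ integer matrix. Its size is $(2b'+1)^d$.

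We use two tools from earlier work. The first is the flat window of~\cite{HIKP}, with their parameter $\alpha$ set to $1/2$.

\begin{lemma}[\cite{HIKP}, Section 7]\label{l:window}
Let $2\le b\le n$ be a power of two and let $0<\delta_1<1$. In $O(b\log(n/\delta_1))$ time one can compute $g\in\mathbb R^{\Z_n}$, supported on $|i|=O(b\log(n/\delta_1))$, with the following property. The function $\Gamma_1(v)=\sum_ig_ie(iv/n)$ on $\Z_n$ is within $\delta_1$ of a function $\Gamma_1'$ that takes values in $[0,1]$, equals $1$ for $|v|\le n/(4b)$, and vanishes for $|v|\ge n/(2b)$.
\end{lemma}

By Parseval's identity $\|g\|_2\le2$, so $\|g\|_1\le2\sqrt n$. The second tool is the permutation used by Indyk and Kapralov~\cite{IK}.

\begin{claim}\label{c:perm}
Let $\sigma$ be a uniformly random invertible matrix modulo $n$, and let $0\ne v\in\Z_n^d$. Then $\Pr[\|\sigma^Tv\|_\infty\le n/b]\le2(3/b)^d$.
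\end{claim}
\begin{proof}
Write $v=2^su$, where $u$ has an odd entry. Then $\sigma^Tv$ is uniform among the vectors of this form, of which there are at least $(n/2^s)^d/2$. If $2^s>n/b$, none of them has norm at most $n/b$. Otherwise at most $(2n/(b2^s)+1)^d\le(3n/(b2^s))^d$ of them do.
\end{proof}

\paragraph{Assumptions.}
The dimension $d$ is constant, $\eps,\delta\in(0,1]$, and $2k\le N$. Arithmetic on complex numbers, rounding, evaluating $e(\cdot)$ and drawing a random number take unit time. The notation $\Ot(\cdot)$ hides factors polynomial in $L$ and in $\log(N/(\eps\delta))$. Where a failure probability $\gamma$ or a bin parameter $B$ appears, it also hides powers of $\log(B/\gamma)$. In particular, $\Lambda=\Ot(1)$.

\section{Algorithm for a single cell}\label{s:cell}

Throughout this section, $z$ is a fixed $2k$-sparse vector of coefficients recovered so far. The residual image is $y=x-W^*z$, and its coefficient vector is $r=c-z$. We fix one subband and write $r(t)=\langle y,\psi_t\rangle$ for its coefficients. For a cell $Q_\ell$, define $F_\ell:\Z_n^d\to\C$ to be zero outside $\cT$, and
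\[
F_\ell(t)=\frac{1}{p(\ell)\sqrt M}\sum_{\omega\in Q_\ell}\wh y(\omega)\overline{P(\omega)}\,e(t\cdot\omega/n)\qquad(t\in\cT).
\]
For $\xi\in\Z_n^d$, let $\omega_\ell(\xi)$ be the point of $Q_\ell$ whose $q$th coordinate is congruent to $\xi_q$ modulo $M_q$, for every $q$.

\begin{claim}\label{c:cell}
If $\ell$ is drawn from $p$, then $\E F_\ell(t)=r(t)$ for all $t\in\cT$, and $\E\|F_\ell\|_2^2\le\Lambda\|r\|_2^2$. Moreover, for every $\ell$ and $\xi$,
\begin{equation}\label{e:sample}
\wt{F_\ell}(\xi)=\frac{\sqrt M}{p(\ell)}\,\wh y(\omega)\overline{P(\omega)},\qquad\text{where }\omega=\omega_\ell(\xi).
\end{equation}
\end{claim}
\begin{proof}
The cells partition $\Z_n^d$, so $\E F_\ell(t)=\langle\wh y,\wh{\psi_t}\rangle=r(t)$. The sum $\sum_{t\in\cT}e(t\cdot(\omega-\xi)/n)$ equals $M$ if $\omega_q\equiv\xi_q\pmod{M_q}$ for all $q$, and is zero otherwise. This gives~\eqref{e:sample}. It also shows that the characters indexed by $Q_\ell$ are orthogonal on $\cT$. Hence
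\[
\|F_\ell\|_2^2=\frac1{p(\ell)^2}\sum_{\omega\in Q_\ell}|\wh y(\omega)|^2|P(\omega)|^2\le\frac{\Lambda}{p(\ell)}\sum_{\omega\in Q_\ell}|\wh y(\omega)|^2 .
\]
Multiplying by $p(\ell)$ and summing over $\ell$ gives $\Lambda\|y\|_2^2=\Lambda\|r\|_2^2$.
\end{proof}

We approximate $F_\ell$ using the procedures in Algorithm~\ref{a:cell}. \textsc{Heavy} finds the large entries of a vector from Fourier samples on a few grids. \textsc{RecoverCell} supplies these samples for $F_\ell$, by querying $\wh x$ and subtracting the contribution of $z$.

\begin{algorithm}[t]
\caption{Recovery from one cell}\label{a:cell}
\begin{algorithmic}
\Procedure{Heavy}{$\wt F,B$}
\State Let $b$ be the least power of two with $2(3/b)^d\le1/(2560(dm+1)B)$.
\If{$b>n/2$}
\State Read all of $\wt F$ and invert it. Every point is a candidate, estimated by the result.
\Else
\For{$K=O(\log(N/\gamma))$ repetitions}
\State Choose an invertible $\sigma$ and a shift $a\in\Z_n^d$ uniformly at random.
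\State Compute the bins~\eqref{e:bins} at the shifts $a$ and $a+2^s\mathbf 1_q$, for $0\le s<m$, $1\le q\le d$.
\State Decode one candidate from the phases in each bin.
\EndFor
\State Estimate each candidate $t$ by the median over repetitions of $U_{\beta(t)}(a)\,e(t\cdot a/n)$.
\EndIf
\State \Return the $4B$ largest estimates, with all other entries zero.
\EndProcedure
\Procedure{RecoverCell}{$\wh x,z,\text{subband},\ell,B$}
\State Run \textsc{Heavy}$(\wt{F_\ell},B)$, computing each grid of samples by~\eqref{e:sample} and Lemma~\ref{l:subtract}.
\State \Return the restriction of its output to $\cT$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\paragraph{Analysis of \textsc{Heavy}.}
This procedure is a simplified $d$-dimensional version of the hashing in~\cite{HIKP}. We prove its guarantee in full, because we need control over both the shape of the sample set and the effect of inexact samples.

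\begin{lemma}\label{l:heavy}
Let $F:\Z_n^d\to\C$, let $\nu\ge\|F\|_2$, let $B$ be a positive integer, and put $\mu=\nu/\sqrt B$. Suppose that every requested value of $\wt F$ is supplied with an arbitrary error of at most $\mu/(2^{d+5}\sqrt N)$. Then with probability at least $1-\gamma$, \textsc{Heavy} returns a $4B$-sparse vector $A$ with
\[
\|F-A\|_\infty\le\mu\qquad\text{and}\qquad\|A\|_2\le3\nu/2 .
\]
It runs in $\Ot(B)$ time and does not need to know $\nu$. Its samples lie on $\Ot(1)$ grids of size $\Ot(B)$, chosen independently of $F$.
\end{lemma}
\begin{proof}
We first show that, with probability $1-\gamma$, every $t$ with $|F(t)|>\mu$ is a candidate and every estimate is within $\mu/4$ of the truth.

If $b>n/2$, then $N=\Ot(B)$ and a single grid covers $\Z_n^d$. The inverse transform has entrywise error at most $\mu/4$, so both properties hold.

Now suppose $b\le n/2$, which implies $B\le N$. Take the window of Lemma~\ref{l:window} with $\delta_1=1/(64dN)$. Let $G$, $\Gamma$ and $\Gamma'$ be the $d$-fold tensor powers of $g$, $\Gamma_1$ and $\Gamma_1'$. Then $|\Gamma-\Gamma'|\le1/(32N)$ and $\|G\|_1\le2^d\sqrt N$. For $\beta\in\Z_{2b}^d$ define
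\begin{equation}\label{e:bins}
U_\beta(a)=\sum_iG_i\,\wt F(\sigma i+a)\,e\Big(\frac{i\cdot\beta}{2b}\Big)
=\sum_tF(t)\,e\Big(\!-\frac{t\cdot a}{n}\Big)\,\Gamma\Big(\frac{n}{2b}\beta-\sigma^Tt\Big).
\end{equation}
The first sum uses one grid of size $\Ot(B)$. Folding $i$ modulo $2b$ and applying an FFT computes it for all $\beta$ in $\Ot(B)$ time.

Fix $t$, and let $\beta(t)$ be a bin whose center $\frac n{2b}\beta(t)$ is within $n/(4b)$ of $\sigma^Tt$ in every coordinate. The computed value of $U_{\beta(t)}(a)$ differs from $F(t)e(-t\cdot a/n)$ by three terms.
\begin{itemize}
\item The sample errors contribute at most $\mu/32$, by the bound on $\|G\|_1$.
\item Replacing $\Gamma$ by $\Gamma'$ contributes at most $\|F\|_1/(32N)\le\nu/(32\sqrt N)\le\mu/32$.
\item Under $\Gamma'$, the point $t$ has weight $1$. Another point $t'$ has weight at most $1$, and has weight $0$ unless $\|\sigma^T(t'-t)\|_\infty\le n/b$. By orthogonality of characters in $a$ and Claim~\ref{c:perm}, the sum over $t'\ne t$ has second moment at most $2(3/b)^d\nu^2$. By the choice of $b$, it exceeds $\mu/16$ with probability at most $1/(10(dm+1))$.
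\end{itemize}
Each of the $dm+1$ shifts is uniform and independent of $\sigma$. So with probability at least $9/10$, the error in bin $\beta(t)$ is at most $\mu/8$ at all of them. Call such a repetition good for $t$.

Suppose the repetition is good and $|F(t)|>\mu$. The phase of $U_{\beta(t)}(a+2^s\mathbf 1_q)/U_{\beta(t)}(a)$ is then within $2\arcsin(1/8)<\pi/2$ of $-2\pi t_q2^s/n$. Given $t_q$ modulo $2^{m-s-1}$, the two possible values of $t_q$ modulo $2^{m-s}$ give phases that differ by $\pi$. Choosing the closer one, for $s=m-1,\dots,0$, recovers $t_q$. Thus $t$ is decoded from its bin.

For any $t$, a good repetition also gives an estimate within $\mu/8$. The median is therefore within $\sqrt2\mu/8\le\mu/4$ with probability $1-e^{-\Omega(K)}$. A union bound over all $N$ points proves the two properties.

It remains to analyze the truncation. Retained entries have error at most $\mu/4$, so $\|A\|_2\le\nu+\sqrt{4B}\,\mu/4=3\nu/2$. Non-candidates have $|F(t)|\le\mu$. If a candidate $t$ is dropped, then one of the $4B$ retained points $t'$ has $|F(t')|\le\nu/\sqrt{4B}=\mu/2$. The estimate at $t$ is at most that at $t'$, so $|F(t)|\le\mu/2+2\cdot\mu/4=\mu$.
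\end{proof}

\paragraph{Analysis of \textsc{RecoverCell}.}
The next lemma performs the subtraction. Taylor expansion is a standard device for non-equispaced transforms~\cite{AD}, and subtraction on unwrapped grids appears in~\cite{Kap}. Here one expansion handles both the binning and the wrapping into $Q_\ell$.

\begin{lemma}\label{l:subtract}
Let $f:\Z_n^d\to\C$ have $k'$ nonzero entries. Fix a cell $Q_\ell$ of any subband, and a grid $(\sigma i+a)_i$ of size $B'$. For $0<\eta<1/2$, all the values $\wt f(\omega_\ell(\sigma i+a))$ can be computed to additive error $\eta\|f\|_1$ in time $(k'+B')\log^{O(1)}(B'/\eta)$.
\end{lemma}
\begin{proof}
Write $\omega(i)=\omega_\ell(\sigma i+a)$. Then $\omega_q(i)=M_q(\ell_q+u_q(i))$, where $u_q(i)\in[0,1)$ is the fractional part of $(\sigma i+a)_q/M_q$. For each $t$ in the support of $f$, write $t_qM_q/n=\tau_q(t)+\alpha_q(t)$ with $\tau_q(t)\in\Z$ and $\alpha_q(t)\in[0,1)$. Since $\tau_q(t)$ is an integer,
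\[
\frac{t\cdot\omega(i)}n\equiv\sum_q\tau_q(t)\frac{(\sigma i+a)_q}{M_q}+\alpha(t)\cdot\ell+\alpha(t)\cdot u(i)\pmod1 .
\]
The first two terms together are an affine function of $i$, say $\lambda(t)\cdot i+\phi(t)$.

Let $b'$ be the radius of the grid, and let $b''\in[b',2b')$ be a power of two. Write $b''\lambda(t)=\beta(t)+\alpha'(t)$ with $\beta(t)\in\Z^d$ and $\alpha'(t)\in[0,1)^d$. Set $X(t)=(\alpha(t),\alpha'(t))$ and $Y(i)=(u(i),i/b'')$. Both lie in $[-1,1]^{2d}$, and
\[
e(-t\cdot\omega(i)/n)=e(-\phi(t))\;e(-\beta(t)\cdot i/b'')\;e(-X(t)\cdot Y(i)).
\]
Since $|X\cdot Y|\le2d$, the last factor is within $\eta$ of its Taylor polynomial of degree $O(\log(1/\eta))$. That polynomial has the form $\sum_\pi C_\pi X(t)^\pi Y(i)^\pi$, with $O(\log^{2d}(1/\eta))$ multi-indices $\pi$.

For each $\pi$, add $f(t)e(-\phi(t))X(t)^\pi$ to the single bin $\beta(t)\bmod b''$, for every $t$ in the support. One FFT on $\Z_{b''}^d$ then gives $\sum_tf(t)e(-\phi(t))X(t)^\pi e(-\beta(t)\cdot i/b'')$ for all $i$. Multiply by $C_\pi Y(i)^\pi$ and sum over $\pi$.
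\end{proof}

\begin{corollary}\label{c:recover}
Let $\nu_\ell=\|F_\ell\|_2+\delta\|z\|_2$. With probability at least $1-\gamma$, \textsc{RecoverCell} returns a $4B$-sparse vector $A$ supported on $\cT$ with
\begin{equation}\label{e:recover}
\|F_\ell-A\|_\infty\le\nu_\ell/\sqrt B\qquad\text{and}\qquad\|A\|_2\le3\nu_\ell/2 .
\end{equation}
It takes $\Ot(k+JB)$ time. It reads $\Ot(B)$ values of $\wh x$, at positions independent of $x$ and $z$.
\end{corollary}
\begin{proof}
For each subband $\kappa$ of the basis, view its part $z_\kappa$ of $z$ as a function on $\Z_n^d$ supported on $\cT_\kappa$. Then
\[
\wh y(\omega)=\wh x(\omega)-\sum_\kappa M_\kappa^{-1/2}P_\kappa(\omega)\,\wt{z_\kappa}(\omega),
\]
where $M_\kappa$ and $P_\kappa$ are the size and the function $P$ of subband $\kappa$. For each grid requested by \textsc{Heavy}, apply Lemma~\ref{l:subtract} to every $z_\kappa$ and substitute in~\eqref{e:sample}. Each $P_\kappa(\omega)$ takes $O(Lm)$ time to evaluate, so a grid costs $\Ot(k+JB)$ time.

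Since $p(\ell)\ge1/(\Lambda N)$, the error in a sample of $\wt{F_\ell}$ is at most $\Lambda N^{3/2}\eta\|z\|_1\le\Lambda N^2\eta\|z\|_2$. With $\eta=\delta/(2^{d+5}\Lambda N^{5/2}\sqrt B)$, this meets the hypothesis of Lemma~\ref{l:heavy} for $\nu=\nu_\ell$. Restricting the output to $\cT$ preserves both of its bounds.
\end{proof}

\section{Algorithm for the general case}\label{s:general}

This section proves the main theorem. The pseudocode is in Algorithm~\ref{a:main}.

\subsection{Intuition}

Normalize $\|r\|_2=1$ and ignore logarithmic factors. It suffices to estimate $r$ with squared error $\eps$ on every set of $2k$ coordinates. Adding such an estimate to $z$ and keeping the $2k$ largest entries, as in iterative hard thresholding~\cite{BD}, reduces the error geometrically until it reaches the tail.

A random cell gives an unbiased estimate with total variance about $1$, so we must average about $1/\eps$ cells. We can afford $k$ bins for each. Their outputs are then accurate only to $1/\sqrt k$ per coordinate, and this error is a bias that averaging does not remove.

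However, the \emph{difference} between the outputs for $2^hk$ and $2^{h-1}k$ bins on the same cell has entries of size about $1/\sqrt{2^hk}$. Its mean can be estimated to accuracy $\sqrt{\eps/k}$ from only $2^{-h}/\eps$ cells. Each level $h$ therefore costs $k/\eps$. Summing the levels leaves only the bias of the last one, which uses $k/\eps$ bins.

\begin{algorithm}[t]
\caption{Sparse wavelet recovery}\label{a:main}
\begin{algorithmic}
\Procedure{EstimateResidual}{$\wh x,z$}
\For{each subband}
\For{$K'=O(\log(N/\gamma))$ repetitions}
\For{$h=0,\dots,\log_2R$}
\State Let $\overline D_h$ be the mean of $R/2^h$ independent copies of $D_h$ (Section~\ref{ss:defs}).
\EndFor
\State $X\gets\sum_h\overline D_h$.
\EndFor
\State On this subband, let $v$ be the coordinatewise median of the $K'$ vectors $X$.
\EndFor
\State \Return $v$.
\EndProcedure
\Procedure{SparseWavelet}{$\wh x,k,\eps,\delta$}
\State $z\gets0$.
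\For{$T=\lceil\log_2(2/\delta^2)\rceil$ rounds}
\State $z\gets$ the $2k$ largest entries of $z+\textsc{EstimateResidual}(\wh x,z)$.
\EndFor
\State \Return $z$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Formal definitions}\label{ss:defs}

Let $R$ be the least power of two such that
\begin{equation}\label{e:R}
R\ge2016\,(5J+24\log_2R+4)\,\Lambda/\eps .
\end{equation}
Thus $R=\Ot(J/\eps)$. For $0\le h\le\log_2R$, let $B_h=2^hk$.

Given a subband, a copy of $D_h$ is generated as follows. Draw a cell $\ell$ from $p$, and let $A_h$ be the output of \textsc{RecoverCell} on this cell with parameter $B_h$. If $h=0$, set $D_0=A_0$. Otherwise run \textsc{RecoverCell} again on the \emph{same} cell with parameter $B_{h-1}$, obtaining $A_{h-1}$, and set $D_h=A_h-A_{h-1}$. All runs use fresh randomness, and all vectors are stored as lists of nonzero entries.

\subsection{Properties of \textsc{EstimateResidual}}

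\begin{lemma}\label{l:estimate}
Let $z$ be $2k$-sparse, $r=c-z$ and $\rho=\|r\|_2+\delta\|z\|_2$. With probability at least $1-\gamma$, the output $v$ satisfies
\[
\|(v-r)_S\|_2^2\le\frac{\eps}{112}\,\rho^2\qquad\text{for every set $S$ of at most $2k$ coefficients.}
\]
The procedure reads $\Ot(J^2k/\eps)$ samples and takes $\Ot(J^3k/\eps)$ time.
\end{lemma}
\begin{proof}
Set the failure probability of \textsc{RecoverCell} so that all calls satisfy~\eqref{e:recover} with probability $1-\gamma/2$. For the analysis, replace the output of any call that violates~\eqref{e:recover} by the $4B$ largest entries of $F_\ell$, which satisfy it. The modified procedure agrees with the real one with probability at least $1-\gamma/2$. Its copies of $D_h$ remain independent, and~\eqref{e:recover} now always holds.

Fix a subband. By Claim~\ref{c:cell},
\[
\E\nu_\ell^2\le2\Lambda\|r\|_2^2+2\delta^2\|z\|_2^2\le2\Lambda\rho^2 .
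\]
We bound the mean squared error of $X(t)$, for $t\in\cT$, in three parts.

\emph{Bias.} The vector $A_h$ has the same distribution in $D_h$ as in $D_{h+1}$. So the expectations telescope, and $\E X=\E A_{\log_2R}$. Since $\E F_\ell(t)=r(t)$, inequality~\eqref{e:recover} gives
\[
|\E X(t)-r(t)|^2\le\frac{\E\nu_\ell^2}{Rk}\le\frac{2\Lambda\rho^2}{Rk}.
\]

\emph{Levels $h\ge1$.} Both $A_h$ and $A_{h-1}$ approximate the same $F_\ell$, so $|D_h(t)|\le(1+\sqrt2)\nu_\ell/\sqrt{B_h}$. The variance of $\overline D_h(t)$ is therefore at most
\[
\frac{2^h}R\cdot\frac{6\,\E\nu_\ell^2}{2^hk}\le\frac{12\Lambda\rho^2}{Rk}.
\]

\emph{Level $0$.} The variance of $\overline D_0(t)$ is at most $V_t:=\E|A_0(t)|^2/R$. By~\eqref{e:recover},
\[
\sum_{t\in\cT}V_t\le\frac94\cdot\frac{\E\nu_\ell^2}R\le\frac{5\Lambda\rho^2}R .
\]

The levels are independent, so
\[
\E|X(t)-r(t)|^2\le\Delta_t^2:=V_t+(12\log_2R+2)\frac{\Lambda\rho^2}{Rk}.
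\]
By Markov's inequality, each $X(t)$ is within $3\Delta_t$ of $r(t)$ with probability at least $8/9$. By the median bound and a union bound over the $N$ coefficients, $|v(t)-r(t)|^2\le18\Delta_t^2$ holds everywhere with probability $1-\gamma/2$. The numbers $V_t$ are deterministic, and their sum over all $J$ subbands is at most $5J\Lambda\rho^2/R$. So for every $S$ with $|S|\le2k$,
\[
\|(v-r)_S\|_2^2\le18\,(5J+24\log_2R+4)\frac{\Lambda\rho^2}R\le\frac{\eps}{112}\rho^2
\]
by~\eqref{e:R}.

For one subband and one repetition, level $h$ makes $O(R/2^h)$ calls with parameter at most $B_h$. By Corollary~\ref{c:recover}, they read $\Ot(Rk)$ samples and take $\Ot(JRk)$ time. Their outputs have $O(Rk)$ nonzero entries in total, so the means and medians fit within this time. Summing over levels, repetitions and subbands gives the stated bounds.
\end{proof}

\subsection{Properties of \textsc{SparseWavelet}}

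Keeping $2k$ entries rather than $k$ makes the loss from thresholding quadratic in the estimation error. The next claim is a variant of an argument of Price and Woodruff~\cite{PW}.

\begin{claim}\label{c:threshold}
Suppose $\|(f-c)_S\|_2\le\eta$ whenever $|S|\le2k$. Let $I$ index the $2k$ largest entries of $f$. Then $\|c-f_I\|_2^2\le\Err^2(c,k)+7\eta^2$.
\end{claim}
\begin{proof}
Let $S$ index the $k$ largest entries of $c$. Then
\[
\|c-f_I\|_2^2=\|(c-f)_I\|_2^2+\Err^2(c,k)+\|c_{S\setminus I}\|_2^2-\|c_{I\setminus S}\|_2^2 .
\]
We have $|I\setminus S|=k+|S\setminus I|\ge2|S\setminus I|$, and each entry of $f$ in $I$ is at least as large in magnitude as each entry outside $I$. Hence $\|f_{S\setminus I}\|_2\le\|f_{I\setminus S}\|_2/\sqrt2$. Using the hypothesis on both sets,
\[
\|c_{S\setminus I}\|_2\le\|c_{I\setminus S}\|_2/\sqrt2+(1+1/\sqrt2)\eta .
\]
Squaring gives $\|c_{S\setminus I}\|_2^2\le\|c_{I\setminus S}\|_2^2+6\eta^2$. Finally, $\|(c-f)_I\|_2^2\le\eta^2$.
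\end{proof}

\begin{theorem}\label{t:main}
Let $W$ be a wavelet packet basis with $J$ subbands, built from any orthonormal filter bank of length $L$. For every image $x$, with probability at least $1-1/N$, \textsc{SparseWavelet} returns a $2k$-sparse vector $z$ with
\[
\|x-W^*z\|_2^2\le(1+\eps)\Err^2(Wx,k)+\delta^2\|x\|_2^2 .
\]
It reads $\Ot(J^2k/\eps)$ values of $\wh x$ non-adaptively and takes $\Ot(J^3k/\eps)$ time. For the standard and the tensor product wavelet bases, both bounds are $\Ot(k/\eps)$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{l:estimate} in each round with $\gamma=1/(NT)$. This is valid because each round uses fresh randomness. Assume all rounds succeed.

Let $E_i=\|c-z\|_2$ after $i$ rounds, so that $E_0=\|c\|_2$. At the start of round $i+1$ we have $\|z\|_2\le E_i+\|c\|_2$. Thus $\rho\le2E_i+\delta\|c\|_2$ and $\rho^2\le8E_i^2+2\delta^2\|c\|_2^2$. Since $(z+v)-c=v-r$, Claim~\ref{c:threshold} applies to $f=z+v$ and gives
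\[
E_{i+1}^2\le\Err^2(c,k)+\frac{\eps}{16}\rho^2\le\Err^2(c,k)+\frac\eps2E_i^2+\frac{\delta^2}8\|c\|_2^2 .
\]
Unrolling this, and using $1/(1-\eps/2)\le1+\eps\le2$, we get
\[
E_T^2\le(1+\eps)\Err^2(c,k)+\frac{\delta^2}4\|c\|_2^2+2^{-T}\|c\|_2^2 .
\]
The last term is at most $\delta^2\|c\|_2^2/2$. As $W$ is unitary, the error bound follows.

The cost is $T=\Ot(1)$ times that in Lemma~\ref{l:estimate}. The sample positions depend only on the random cells, matrices and shifts, all of which can be drawn in advance.
\end{proof}

If $c$ is $k$-sparse with integer entries of size $N^{O(1)}$, then taking $\delta=N^{-O(1)}$ and rounding $z$ recovers $c$ exactly. If a fixed noise vector $\zeta$ is added to $\wh x$, the $\ell_2$ error bound grows by $O(\|\zeta\|_2)$, because $\Err(\cdot,k)$ is $1$-Lipschitz.

\section{Reducing sparse gradients to sparse Haar coefficients}\label{s:tv}

Let $d=2$. The gradient $\nabla x$ lists the differences of $x$ across the edges between adjacent pixels. Let $\tau_s(x)$ be the $\ell_1$ norm of $\nabla x$ after its $s$ largest entries are removed. The link between gradients and Haar coefficients used below is an elementary form of the one in~\cite{NW,KW}.

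\begin{corollary}\label{c:tv}
From $\Ot(s)$ non-adaptive samples of $\wh x$, and in $\Ot(s)$ time, one can compute the Haar coefficients of an image $x'$ such that, with probability at least $1-1/N$,
\[
\|x-x'\|_2\le\tau_s(x)/\sqrt s+\delta\|x\|_2 .
\]
\end{corollary}
\begin{proof}
Use the full standard Haar basis. A non-constant basis vector $\psi$ is supported on a dyadic square $Q$ of side $2^j$ and has entries $\pm2^{-j}$. Along some axis, it changes sign under translation by $2^{j-1}$ from one half of $Q$ to the other. Pair the pixels accordingly, and join each pair by a straight path. An edge lies on at most $2^{j-1}$ paths, so $|\langle x,\psi\rangle|$ is at most half the $\ell_1$ norm of $\nabla x$ inside $Q$.

Each edge lies inside the supports of at most $3m$ non-constant basis vectors. Set aside the constant vector and the at most $3ms$ vectors whose supports contain one of the $s$ largest edges. The other coefficients have $\ell_1$ norm at most $\tau:=3m\tau_s(x)/2$. After the $9m^2s$ largest of them are removed, the rest have squared $\ell_2$ norm at most $\tau^2/(9m^2s)=\tau_s(x)^2/(4s)$.

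Apply Theorem~\ref{t:main} with $k=1+3ms+9m^2s$ and $\eps=1$. If $2k>N$, read all of $\wh x$ instead.
\end{proof}

\section{Lower Bound}\label{s:lower}

The standard and the tensor product wavelet bases both contain the finest-scale subband $(1,\dots,1)$. Its $N/2^d$ vectors satisfy $|\wh{\psi_t}(\omega)|^2\le2^d/N$ at every frequency. As in the adaptive lower bound of~\cite{HIKP}, such flatness limits what any one sample can reveal. We use it in a standard Gaussian estimation argument.

\begin{theorem}\label{t:lower}
Let $W$ contain the subband $(1,\dots,1)$. Suppose $100\le k\le\eps^2N/2^d$ and $\delta^2\le\eps/50$. Any algorithm that achieves~\eqref{e:goal} with probability $2/3$ for every image must read more than $k/(250\cdot2^d\eps)$ samples. This holds even if it samples adaptively and its output is not sparse.
\end{theorem}
\begin{proof}
Let $S$ be a set of $k$ coefficients in this subband, and let $\Pi$ be the projection onto $S$. Draw $c$ from the centered circular complex Gaussian with covariance $C=I+\lambda\Pi$, where $\lambda=20\eps N/k\ge1$. Then $C^2\preceq I+3\lambda^2\Pi$, and since $k\le\eps^2N$,
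\[
\tr C=N+20\eps N,\qquad\tr C^2\le N+3\lambda^2k\le1201\,\eps^2N^2/k .
\]
Recall that the squared norm of such a Gaussian has mean $\tr C$ and variance $\tr C^2$.

It suffices to consider a deterministic algorithm that reads $s\le k/(250\cdot2^d\eps)$ distinct samples. Its observations are $\Phi c$, where $\Phi$ has $s$ orthonormal rows. Each row has squared norm at most $2^dk/N$ on $S$. Each row is also determined by the earlier observations. So, given the transcript, $c$ is Gaussian with covariance
\[
C'=C-C\Phi^*(\Phi C\Phi^*)^{-1}\Phi C .
\]
Since $\Phi C\Phi^*\succeq I$,
\[
\tr(C-C')\le\tr(\Phi C^2\Phi^*)\le s\Big(1+3\lambda^2\frac{2^dk}N\Big)\le1201\cdot2^d\,\frac{s\eps^2N}k\le5\eps N .
\]
Thus $\tr C'\ge N+15\eps N$. Also $\tr C'^2\le\tr C^2$, because $0\preceq C'\preceq C$.

By Anderson's inequality~\cite{And}, among balls of a given radius, the one centered at the mean has the largest Gaussian measure. Chebyshev's inequality then shows that any output $z$ has
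\[
\Pr\big[\|c-z\|_2^2\le N+10\eps N\big]\le\frac{\tr C^2}{(5\eps N)^2}\le\frac{49}k .
\]
On the other hand, Chebyshev's inequality gives $\Err^2(c,k)\le\|c-c_S\|_2^2\le(1+\eps)N$ except with probability $1/k$. It gives $\|c\|_2^2\le42N$ except with probability $3/k$. When both hold, the right side of~\eqref{e:goal} is at most $N+4\eps N$. The success probability is therefore at most $53/k<2/3$.
\end{proof}

\section{Efficient Constructions of Envelopes}\label{s:env}

We first treat one axis. Fix a word $w$ of length $j$. For $u\in[0,1]$ and $0\le\ell<2^j$, let $f_\ell(u)=P_w((\ell+u)/2^j)$.

\begin{claim}\label{c:bits}
For each $u$, the numbers $|f_\ell(u)|^2$ form a probability distribution on $\ell$, which can be sampled in $O(Lj)$ time.
\end{claim}
\begin{proof}
We have
\[
|f_\ell(u)|^2=\prod_{i=1}^j\Big|H_{w_{j-i+1}}\Big(\frac{\ell+u}{2^i}\Big)\Big|^2 .
\]
The $i$th factor depends only on the lowest $i$ bits of $\ell$. Flipping the $i$th bit shifts its argument by $1/2$ modulo $1$. By~\eqref{e:qmf}, this factor is a conditional distribution for the $i$th bit given the lower ones. So the bits can be drawn in order.
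\end{proof}

This distribution depends on the position $u$ within the cell, whereas an envelope must serve all positions. A mixture over a few positions is enough.

\begin{claim}\label{c:cheb}
Let $D=35L+m$, and let $u_1,\dots,u_D$ be the Chebyshev nodes of $[0,1]$. For all $\ell$ and all $u\in[0,1]$,
\[
|f_\ell(u)|^2\le4\sum_{i=1}^D|f_\ell(u_i)|^2+2/n^2 .
\]
\end{claim}
\begin{proof}
The trigonometric polynomial $P_w$ has degree at most $L2^j$ and is bounded by $1$. Bernstein's inequality gives $|f_\ell^{(D)}|\le(2\pi L)^D$. So on $[0,1]$, $f_\ell$ differs from its interpolating polynomial at the $D$ nodes by at most
\[
(2\pi L)^D/D!\le(2\pi eL/D)^D\le2^{-D}\le1/n .
\]
Let $l_1,\dots,l_D$ be the Lagrange basis polynomials, and let $T_\iota$ be the Chebyshev polynomials rescaled to $[0,1]$. Then $l_i(u)=\frac1D\big(1+2\sum_{\iota=1}^{D-1}T_\iota(u_i)T_\iota(u)\big)$. Discrete orthogonality at the nodes gives
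\[
\sum_il_i(u)^2=\frac1D\Big(1+2\sum_{\iota=1}^{D-1}T_\iota(u)^2\Big)\le2 .
\]
By Cauchy--Schwarz, the interpolant has squared magnitude at most $2\sum_i|f_\ell(u_i)|^2$. The claim follows from $(a+b)^2\le2a^2+2b^2$.
\end{proof}

\begin{lemma}\label{l:env}
Every subband has a $\Lambda$-envelope with $\Lambda=(4(D+1))^d$ that can be sampled and evaluated in $O(DLm)$ time.
\end{lemma}
\begin{proof}
For one axis, set
\[
p(\ell)=\frac1{D+1}\Big(2^{-j}+\sum_{i=1}^D|f_\ell(u_i)|^2\Big).
\]
By Claim~\ref{c:bits}, this is a uniform mixture of $D+1$ distributions, each of which can be sampled and evaluated in $O(Lm)$ time. A frequency $\omega$ in the $\ell$th cell has $\omega/n=(\ell+u)/2^j$ for some $u\in[0,1)$. Since $2^{-j}\ge1/n$, Claim~\ref{c:cheb} shows that $4(D+1)p(\ell)$ is at least both $|P_w(\omega/n)|^2$ and $1/n$. The product of these distributions over the $d$ axes is the required envelope.
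\end{proof}

\section{Open questions}\label{s:open}

\begin{itemize}
\item Determine the right power of $\log N$ in the running time and in the number of samples.
\item Obtain an $\ell_\infty/\ell_2$ guarantee in $\Ot(k)$ time for every filter bank. Our bound on the variances $V_t$ holds only for their sum.
\item Remove the exponential dependence on $d$.
\item Extend the algorithm to biorthogonal wavelets, and to redundant systems with many subbands such as curvelets.
\item Match our running time when the samples must lie along a few lines or spirals, as they do in MRI scanners.
\end{itemize}

\end{document}
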